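\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{question}{Question}

\newcommand{\wdt}{\operatorname{wd}}
\newcommand{\Hq}{\mathcal H_q}

\title{Rapid decay and folded walks in Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Coxeter groups, inversion sets, Hecke algebras, rapid decay, Kac--Moody groups, Baum--Connes conjecture}
\subjclass[2020]{Primary 20F55; secondary 20C08; 20E42; 22D25; 46L80}

\begin{document}

\begin{abstract}
The Hecke algebra of a Coxeter system $(W,S)$ with positive parameters acts by bounded operators on $\ell^2(W)$. A Haagerup inequality, or rapid decay property, says that the operator norm exceeds the $\ell^2$-norm by at most a polynomial in the length. Such inequalities are known for group algebras of Coxeter groups, for affine Hecke algebras and for right-angled Hecke algebras.

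We prove one for every Coxeter system of finite rank and all positive parameters. It follows that: (1) every group acting properly and Weyl-transitively on a thick locally finite building, and in particular every complete Kac--Moody group over a finite field, has rapid decay and satisfies the Baum--Connes conjecture; (2) in irreducible indefinite type, the reduced Hecke $C^*$-algebra is simple with a unique trace for all parameters close to $1$. The proof resembles the sandwich argument of Dyer, Fishel, Hohlweg and Mark, but treats pairs of inversion sets.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $(W,S)$ be a Coxeter system, with $S$ finite and nonempty and with length function $\ell$. Choose positive real numbers $q=(q_s)_{s\in S}$ such that $q_s=q_t$ whenever $s$ and $t$ are conjugate, and put $p_s=q_s^{1/2}-q_s^{-1/2}$. The \emph{Hecke algebra} $\Hq$ is the complex algebra with basis $(T_w)_{w\in W}$, unit $T_e$ and multiplication
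\begin{equation}\label{eq:Hecke}
T_sT_w=\begin{cases}T_{sw}&\text{if } \ell(sw)>\ell(w),\\ T_{sw}+p_sT_w&\text{if } \ell(sw)<\ell(w).\end{cases}
\end{equation}
Declaring this basis orthonormal gives a norm $\|\cdot\|_2$, with completion $\ell^2(W)$. Left multiplication by $f\in\Hq$ is a bounded operator on $\ell^2(W)$, whose norm we denote by $\|f\|$. The completion of $\Hq$ for this second norm is the \emph{reduced Hecke $C^*$-algebra} $C^*_q(W)$; see \cite[Chapter~19]{Da08} and \cite{CKL21}.

Write $\Hq^{\le d}$ for the span of the $T_w$ with $\ell(w)\le d$. The dimension of this space grows exponentially in general, and so do the obvious bounds for $\|f\|/\|f\|_2$ on it. Our first main result gives a polynomial bound.

\begin{thm}\label{thm:Main1}
There are constants $C$ and $D$, depending only on $(W,S)$, such that for all parameters $q$, all $d\in\mathbb N$ and all $f\in\Hq^{\le d}$,
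\[
\|f\|\le C\kappa^D(1+d)^{10D}\|f\|_2,\qquad\text{where }\kappa=\max\big(1,\max_{s\in S}|p_s|\big).
\]
\end{thm}

A type-preserving action on a building is \emph{Weyl-transitive} if it is transitive on the pairs of chambers at each given Weyl distance. Our second main result concerns such actions.

\begin{thm}\label{thm:Main2}
Let $G$ be a second countable locally compact group acting Weyl-transitively, with compact open chamber stabilizers, on a thick locally finite building of type $(W,S)$.
\begin{enumerate}
\item The group $G$ has the rapid decay property.
\item The group $G$ satisfies the Baum--Connes conjecture with trivial coefficients: the assembly map $K_*^{\mathrm{top}}(G)\to K_*(C^*_r(G))$ is an isomorphism.
\end{enumerate}
\end{thm}

The theorem applies to complete Kac--Moody groups over finite fields \cite[Chapter~8]{Ma18}. Those of $2$-spherical type over a large enough field have Kazhdan's property (T) \cite{DJ02}, so the Higson--Kasparov theorem \cite{HK01} does not cover them.

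Theorem~\ref{thm:Main1} also has the following consequence.

\begin{thm}\label{thm:Main3}
Assume that $(W,S)$ is irreducible and neither finite nor affine. For all $q$ close enough to $1$, the algebra $C^*_q(W)$ is simple and has a unique tracial state.
\end{thm}

Our proof has a parallel in the work of Dyer, Fishel, Hohlweg and Mark on Shi arrangements \cite{DFHM}. They compare two inversions of an element $w$ inside the maximal dihedral reflection subgroup that contains both. Iterating this comparison, they sandwich each short inversion of $w$ between a left and a right descent root. The right half of the sandwich follows from the left half through the map $\beta\mapsto-w^{-1}(\beta)$.

We make a similar comparison for two inversion sets at a time. A nonzero structure constant of $\Hq$ is viewed as a triangle with sides $x,y,z\in W$. The role of the descent roots is played by the two \emph{corners} of a side, which are the sets of inversions it shares with its two neighbors. Theorem~\ref{thm:Sandwich}, on which everything else rests, says that each inversion of a side is obtained from its left corner or from its right corner by a bounded number of reflections. As a result, a side and its pair of corners determine each other up to polynomially many choices.

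\medskip

We now place these results in context. Rapid decay was discovered by Haagerup for free groups \cite{Ha79} and developed by Jolissaint \cite{Jo90}. For $q=1$, Theorem~\ref{thm:Main1} follows from the theorem of Chatterji and Ruane \cite{CR05}, applied to the cube complex of Niblo and Reeves \cite{NR03}. In that case corners encode medians in the cube complex, and our counting argument in \S\ref{ss:Trilinear} is modeled on theirs; see also \cite{Sa15}. In affine type, rapid decay belongs to the theory of the Schwartz algebra \cite{Vi90,Op04}. Caspers, Klisse and Larsen \cite{CKL21} proved it for right-angled Hecke algebras, using their graph product structure, and deduced uniqueness of the trace near $q=1$. Klisse \cite{Kl23} then determined which right-angled Hecke $C^*$-algebras are simple. To our knowledge the general case of Theorem~\ref{thm:Main1} was open.

One ingredient is that the structure constants of $\Hq$ have bounded degree in the $p_s$. This was conjectured by Lusztig \cite[Chapter~13]{Lu03} and proved by Chen and Hu \cite{CH25} by means of sets of pairwise intersecting hyperplanes. We include a proof, because it follows quickly from the dihedral comparison that we need anyway.

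In Theorem~\ref{thm:Main2}(2), injectivity is due to Kasparov and Skandalis \cite{KS03}. The case of reductive groups over local fields is due to Lafforgue \cite{La02}, and a manuscript of Carbone \cite{Ca} discusses Kac--Moody groups of affine and hyperbolic type. We know of no earlier proof of surjectivity in arbitrary type. The passage from (1) to (2) is Lafforgue's method, and our contribution is (1).

Roots and folded walks are reviewed in \S\ref{se:Combin}, and corners are studied in \S\ref{se:Corners}. Theorems~\ref{thm:Main1} and~\ref{thm:Main3} are proved in \S\ref{se:Haagerup}, and Theorem~\ref{thm:Main2} in \S\ref{se:Buildings}.

\section{Coxeter combinatorics of roots and walks}\label{se:Combin}

Our references for Coxeter groups are \cite{BB05} and \cite[\S2]{DFHM}. We write $sw<w$ when $\ell(sw)<\ell(w)$. Every finite subgroup of $W$ is conjugate to a subgroup of a finite standard parabolic subgroup \cite[\S4.5]{BB05}. We let $h$ be the largest order of a finite subgroup of $W$.

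\subsection{Root system and inversion sets}
Let $(V,B)$ be the standard geometric representation, with simple roots $\alpha_s$ and root system $\Phi=\Phi^+\sqcup\Phi^-$. We have $B(\beta,\beta)=1$ for $\beta\in\Phi$, and the reflection in $\beta$ is $s_\beta(v)=v-2B(\beta,v)\beta$. The \emph{inversion set} of $w\in W$ is
\[
\Phi(w)=\{\beta\in\Phi^+\mid w^{-1}(\beta)\in\Phi^-\}.
\]
It has $\ell(w)$ elements, and $\beta\mapsto-w^{-1}(\beta)$ is a bijection from $\Phi(w)$ to $\Phi(w^{-1})$. We have $sw<w$ if and only if $\alpha_s\in\Phi(w)$, and in that case
\begin{equation}\label{eq:Inv}
\Phi(w)=\{\alpha_s\}\sqcup s(\Phi(sw)).
\end{equation}

\subsection{Maximal dihedral reflection subgroups}
Two distinct positive roots $\beta,\gamma$ lie in the root system $\Phi\cap(\mathbb R\beta+\mathbb R\gamma)$ of a unique maximal dihedral reflection subgroup. If both belong to $\Phi(w)$, then so does every root lying \emph{between} them, that is, in the cone that they span. There are infinitely many such roots when $B(\beta,\gamma)\le-1$; see \cite[\S4.5]{BB05}. Hence
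\begin{equation}\label{eq:Angle}
B(\beta,\gamma)>-1\qquad\text{for all }\beta,\gamma\in\Phi(w).
\end{equation}

\begin{lem}\label{lem:Dihedral}
Let $sw<w$ and $\gamma\in\Phi(w)$. If $B(\alpha_s,\gamma)\le0$, then $s(\gamma)\in\Phi(w)$.
\end{lem}
\begin{proof}
The root $s(\gamma)=\gamma-2B(\alpha_s,\gamma)\alpha_s$ lies between $\alpha_s$ and $\gamma$.
\end{proof}

\subsection{Dominance order and width}
For $\gamma,\beta\in\Phi$, write $\gamma\preceq\beta$ if every $w\in W$ with $w(\beta)\in\Phi^-$ also satisfies $w(\gamma)\in\Phi^-$. This is the \emph{dominance order} of \cite{BH93,Fu12}. It is a $W$-invariant partial order, it is reversed by $\beta\mapsto-\beta$, and two roots $\beta,\gamma$ are comparable if and only if $B(\beta,\gamma)\ge1$; see \cite[Lemma~3.2]{Fu12}.

By an \emph{ideal} we mean a lower order ideal of $(\Phi^+,\preceq)$. Inversion sets and their intersections are ideals. The \emph{width} $\wdt(X)$ of a finite set $X\subseteq\Phi$ is the largest size of an antichain in $X$. It is unchanged when $X$ is translated by an element of $W$.

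\begin{prop}[Niblo--Reeves \cite{NR03}]\label{prop:Width}
The number $D=\sup_{w\in W}\wdt(\Phi(w))$ is finite.
\end{prop}
\begin{proof}
The set $\mathcal C$ of values in $(-1,1)$ taken by $B$ on pairs of roots is finite \cite[\S4.5]{BB05}. Let $X$ be an antichain in $\Phi(w)$. By Eq.~\eqref{eq:Angle}, $B(\beta,\gamma)\in\mathcal C$ for distinct $\beta,\gamma\in X$. So for $\beta\in X$, the polynomial $v\mapsto\prod_{c\in\mathcal C}(B(\beta,v)-c)$ vanishes on $X\setminus\{\beta\}$ but not at $\beta$. These polynomials are linearly independent and have degree $|\mathcal C|$, which bounds $|X|$.
\end{proof}

This is the constant $D$ of Theorem~\ref{thm:Main1}. For instance, $D=|\Phi^+|$ if $W$ is finite, and $D$ is the largest size of a set of pairwise commuting generators if $W$ is right-angled.

A finite ideal is determined by its maximal elements, and a set with at most $M$ elements has at most $(1+M)^D$ subsets of size at most $D$. This gives the following.

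\begin{cor}\label{cor:Ideals}
Let $E\subseteq\Phi$ with $|E|\le M$. There are at most $(1+M)^D$ ideals that are contained in some inversion set and have all their maximal elements in $E$.
\end{cor}

\subsection{Folded walks}
The algebra $\Hq$ has an antilinear anti-involution given by $T_w^*=T_{w^{-1}}$, and a trace $\tau$ given by the coefficient of $T_e$. We have $\tau(T_xT_y)=\delta_{xy,e}$; see \cite[Chapter~10]{Lu03}. Thus $\|f\|_2^2=\tau(f^*f)$, and $\tau(T_xT_yT_z)$ is the coefficient of $T_{z^{-1}}$ in $T_xT_y$.

\begin{defi}
Let $x=s_1\cdots s_r$ be a reduced word. A \emph{walk} along this word is a sequence $(v_0,\dots,v_r)$ in $W$ in which each step $i\in\{1,\dots,r\}$ is either
\begin{itemize}
\item a \emph{crossing}: $v_i=s_iv_{i-1}$; or
\item a \emph{fold}: $v_i=v_{i-1}$ and $s_iv_i<v_i$.
\end{itemize}
Step $i$ is \emph{left-descending} if $s_iv_{i-1}<v_{i-1}$, and \emph{right-descending} if $s_iv_i<v_i$.
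\end{defi}

A fold is both left- and right-descending, and a crossing is exactly one of the two. Read backwards, a walk along $s_1\cdots s_r$ becomes a walk along $s_r\cdots s_1$, with left and right exchanged. Expanding $T_{s_1}\cdots T_{s_r}T_y$ by Eq.~\eqref{eq:Hecke} gives
\begin{equation}\label{eq:Walks}
\tau(T_xT_yT_z)=\sum_{(v_0,\dots,v_r)}\ \prod_{i\text{ a fold}}p_{s_i},
\end{equation}
where the sum is over the walks with $v_0=z^{-1}$ and $v_r=y$.

\section{Corners}\label{se:Corners}

\subsection{Triangles and their corners}
For $u,v\in W$, put $\Gamma(u,v)=\Phi(u)\cap\Phi(v)$.

\begin{defi}
A \emph{triangle} is a triple $(x,y,z)\in W^3$ with $\tau(T_xT_yT_z)\ne0$. The \emph{left corner} of its side $x$ is $\Gamma(x,z^{-1})$, and the \emph{right corner} of $x$ is $\Gamma(x^{-1},y)$.
\end{defi}

Since $\tau$ is a trace, $(y,z,x)$ and $(z,x,y)$ are triangles as well, and they define the corners of $y$ and $z$. The right corner of each side is the left corner of the next.

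\begin{ex}\label{ex:A2}
If $q=1$, the triangles are the triples with $xyz=e$. If $a$ and $b$ are the left and right corners of $x$, then $\Phi(x)=a\sqcup-x(b)$.

This fails for $q\ne1$. In type $A_2$, take $x=sts$ and $y=z=ts$. The only walk in Eq.~\eqref{eq:Walks} is $(st,st,tst,ts)$, so $\tau(T_xT_yT_z)=p_s$. Here $a=-x(b)=\{\alpha_s,\alpha_s+\alpha_t\}$, and the inversion $\alpha_t$ of $x$ is missed by both corners. However, $\alpha_t$ is the reflection of one root of $a$ in the other.
\end{ex}

The example suggests the following definition.

\begin{defi}
An \emph{enlargement} of a finite set $a\subseteq\Phi$ is a set obtained from $a$ by applying, at most $D$ times, an operation of the form $E\mapsto E\cup s_\beta(E)$ with $\beta\in E$.
\end{defi}

If $|a|\le d$, then every enlargement of $a$ has at most $2^Dd$ elements, and there are at most $(1+2^Dd)^D$ enlargements of $a$. Here is the sandwich property for triangles.

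\begin{thm}\label{thm:Sandwich}
Let $(x,y,z)$ be a triangle, and let $a$ and $b$ be the left and right corners of $x$. There are enlargements $E$ of $a$ and $F$ of $b$ such that
\[
\Phi(x)\subseteq E\cup-x(F).
\]
\end{thm}

We prove it by following a corner along a walk.

\subsection{The effect of a fold}
In this subsection $s\in S$ and $u,v\in W$ satisfy $su<u$ and $sv<v$. A fold replaces $\Gamma(u,v)$ by $\Gamma(su,v)$.

Let $\gamma\in\Gamma(su,v)$. In the maximal dihedral root subsystem containing $\alpha_s$ and $\gamma$, the set $\Phi(v)$ runs from $\alpha_s$ at least as far as $\gamma$, and $\Phi(u)$ runs from $\alpha_s$ at least as far as $s(\gamma)$. So both sets contain whichever of these two roots is nearer to $\alpha_s$. The next proposition makes this precise.

\begin{prop}\label{prop:Key}
Let $\gamma\in\Gamma(su,v)$ and $c=B(\alpha_s,\gamma)$. Then $|c|<1$. Moreover:
\begin{enumerate}
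\item if $c\ge0$, then $\gamma\in\Gamma(u,v)$;
\item if $c\le0$, then $s(\gamma)\in\Gamma(u,v)$.
\end{enumerate}
In particular, $s(\Gamma(su,v))\subseteq\Gamma(u,v)\cup s(\Gamma(u,v))$.
\end{prop}
\begin{proof}
We have $\alpha_s,\gamma\in\Phi(v)$, and $\alpha_s,s(\gamma)\in\Phi(u)$ by Eq.~\eqref{eq:Inv}. Also $B(\alpha_s,s(\gamma))=-c$. So Eq.~\eqref{eq:Angle} gives $c>-1$ and $-c>-1$. If $c\ge0$, Lemma~\ref{lem:Dihedral} applied to $s(\gamma)\in\Phi(u)$ gives $\gamma\in\Phi(u)$. If $c\le0$, the same lemma applied to $\gamma\in\Phi(v)$ gives $s(\gamma)\in\Phi(v)$.
\end{proof}

\begin{prop}\label{prop:Drop}
We have $\wdt(\Gamma(su,v))<\wdt(\Gamma(u,v))$.
\end{prop}
\begin{proof}
Let $X$ be an antichain in $\Gamma(su,v)$. We construct an antichain of size $|X|+1$ in $\Gamma(u,v)$. Put
\[
A=\{\gamma\in X\mid B(\alpha_s,\gamma)\ge0\},\qquad A'=s(X\setminus A).
\]
By Proposition~\ref{prop:Key}, $A$ and $A'$ are antichains in $\Gamma(u,v)$, and
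\begin{equation}\label{eq:Sign}
0\le B(\alpha_s,\eta)<1\qquad\text{for all }\eta\in A\cup A'.
\end{equation}
Let $A_1$ be the set of maximal elements of $A\cup A'$, and let
\[
A_2=(A\cap A')\cup\big((A\cup A')\setminus A_1\big).
\]
An element of $A\cap A'$ is comparable to no other element of $A\cup A'$, and $A\cup A'$ contains no chain of three elements. Therefore $A_1$ and $A_2$ are antichains and $|A_1|+|A_2|=|A|+|A'|=|X|$. We check two facts.

\smallskip
(i) \emph{We have $s(A_2)\subseteq\Gamma(u,v)$.} Each $\eta\in A_2$ lies weakly below an element of $A$, and also weakly below an element of $A'$. The first fact gives $\eta\in\Phi(su)$, so that $s(\eta)\in\Phi(u)$. The second shows that the positive root $s(\eta)$ lies weakly below an element of $X$, so that $s(\eta)\in\Phi(v)$.

\smallskip
(ii) \emph{We have $B(\eta,s(\eta'))<1$ for $\eta\in A_1$ and $\eta'\in A_2$.} Suppose that one of $\eta,\eta'$ lies in $A$ and the other lies in $A'$. Then $B(\eta,s(\eta'))=B(s(\eta),\eta')$ is the value of $B$ on an element of $A$ and an element of $X\setminus A$, so it is less than $1$. Otherwise $\eta$ and $\eta'$ both lie in $A\setminus A'$ or both lie in $A'\setminus A$. Then $\eta'\notin A_1$, so $\eta$ and $\eta'$ are distinct elements of one antichain. By Eq.~\eqref{eq:Sign},
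\[
B(\eta,s(\eta'))=B(\eta,\eta')-2B(\alpha_s,\eta)B(\alpha_s,\eta')\le B(\eta,\eta')<1.
\]

By (i), (ii) and Eq.~\eqref{eq:Sign}, the union $\{\alpha_s\}\cup A_1\cup s(A_2)$ is disjoint and is an antichain in $\Gamma(u,v)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Sandwich}}
Fix a reduced word $x=s_1\cdots s_r$ and put
\[
x_i=s_1\cdots s_i,\qquad u_i=s_{i+1}\cdots s_r,\qquad\beta_i=x_{i-1}(\alpha_{s_i}).
\]
Thus $\Phi(x)=\{\beta_1,\dots,\beta_r\}$. The next proposition contains the left half of the sandwich.

\begin{prop}\label{prop:Left}
Let $(v_0,\dots,v_r)$ be a walk along $s_1\cdots s_r$.
\begin{enumerate}
\item The walk has at most $D$ folds.
\item Some enlargement of $\Gamma(x,v_0)$ contains $\beta_i$ for every left-descending step $i$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $\Gamma_i=x_i(\Gamma(u_i,v_i))$, so that $\Gamma_0=\Gamma(x,v_0)$. If step $i$ is left-descending, then $\alpha_{s_i}\in\Gamma(u_{i-1},v_{i-1})$, and so $\beta_i\in\Gamma_{i-1}$.

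Suppose that step $i$ is a crossing, and let $\gamma\in\Gamma(u_i,v_i)$. Then $s_i(\gamma)\in\Phi(u_{i-1})$ by Eq.~\eqref{eq:Inv}, and $v_{i-1}^{-1}s_i(\gamma)=v_i^{-1}(\gamma)\in\Phi^-$. So $s_i(\gamma)\in\Gamma(u_{i-1},v_{i-1})$. Hence $\Gamma_i\subseteq\Gamma_{i-1}$.

Suppose that step $i$ is a fold. Apply Propositions~\ref{prop:Key} and~\ref{prop:Drop} with $s=s_i$, $u=u_{i-1}$ and $v=v_{i-1}=v_i$, and translate by $x_{i-1}$. Since $x_{i-1}s_ix_{i-1}^{-1}=s_{\beta_i}$, we get
\[
\Gamma_i\subseteq\Gamma_{i-1}\cup s_{\beta_i}(\Gamma_{i-1})\qquad\text{and}\qquad\wdt(\Gamma_i)<\wdt(\Gamma_{i-1}).
\]

The width of $\Gamma_i$ therefore starts at a value at most $D$, never increases, and drops at each fold. This proves (1).

For (2), let $E_0=\Gamma_0$. Put $E_i=E_{i-1}$ if step $i$ is a crossing, and $E_i=E_{i-1}\cup s_{\beta_i}(E_{i-1})$ if it is a fold. By induction $\Gamma_i\subseteq E_i$ for all $i$. So $\beta_i\in E_{i-1}$ for every left-descending step $i$, and in particular for every fold. By (1), $E_r$ is an enlargement of $\Gamma_0$.
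\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Sandwich}]
By Eq.~\eqref{eq:Walks}, there is a walk along $s_1\cdots s_r$ from $z^{-1}$ to $y$. Proposition~\ref{prop:Left} gives an enlargement $E$ of $a$ that contains $\beta_i$ for every left-descending step $i$.

Now read the walk backwards. It starts at $y$ and follows a reduced word for $x^{-1}$, in which the letter $s_i$ carries the root $s_r\cdots s_{i+1}(\alpha_{s_i})=-x^{-1}(\beta_i)$. The same proposition gives an enlargement $F$ of $b$ that contains $-x^{-1}(\beta_i)$ for every right-descending step $i$. Every step is left- or right-descending, so the theorem follows.
\end{proof}

A walk ending at $y$ is determined by its set of folds. So Proposition~\ref{prop:Left}(1) and Eq.~\eqref{eq:Walks} also give the following bound.

\begin{cor}\label{cor:Coeff}
For all $x,y,z\in W$ we have $|\tau(T_xT_yT_z)|\le\kappa^D(1+\ell(x))^D$.
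\end{cor}

\subsection{Recovering a side from its corners}

\begin{prop}\label{prop:Glue}
Let $E,F\subseteq\Phi$ have at most $M$ elements each. There are at most $h(1+M)^{2D}$ elements $x\in W$ such that $\Phi(x)\subseteq E\cup-x(F)$.
\end{prop}
\begin{proof}
Given such an element $x$, let $I\subseteq\Phi(x)$ be the ideal generated by $E\cap\Phi(x)$, and put $J=-x^{-1}(\Phi(x)\setminus I)$. The bijection $\beta\mapsto-x^{-1}(\beta)$ from $\Phi(x)$ to $\Phi(x^{-1})$ reverses the dominance order, so $J$ is an ideal contained in $\Phi(x^{-1})$. The hypothesis gives $J\subseteq F$. By Corollary~\ref{cor:Ideals}, there are at most $(1+M)^{2D}$ possible pairs $(I,J)$. It remains to show that each pair arises from at most $h$ elements $x$.

For a finite set $Y\subseteq\Phi^+$, let $\Omega_Y=(\Phi^+\setminus Y)\cup(-Y)$. We have $x(\Phi^+)=\Omega_{\Phi(x)}$ and $-x(J)=\Phi(x)\setminus I$. Thus $x(\Omega_J)$ is obtained from $\Omega_{\Phi(x)}$ by making the roots of $\Phi(x)\setminus I$ positive again, that is,
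\[
x(\Omega_J)=\Omega_I.
\]
So all elements giving the pair $(I,J)$ lie in one coset of the stabilizer of $\Omega_I$. For $g$ in this stabilizer, counting symmetric differences gives
\[
2\ell(g)=|g(\Phi^+)\,\triangle\,\Phi^+|\le|g(\Phi^+)\,\triangle\, g(\Omega_I)|+|\Omega_I\,\triangle\,\Phi^+|=4|I|.
\]
The stabilizer is therefore a finite subgroup of $W$, and has order at most $h$.
\end{proof}

Let $X_d(a,b)$ be the set of $x\in W$ with $\ell(x)\le d$ that occur as a side of some triangle with left corner $a$ and right corner $b$.

\begin{cor}\label{cor:Count}
Let $d\in\mathbb N$.
\begin{enumerate}
\item Each $x\in W$ belongs to $X_d(a,b)$ for at most $(1+d)^{2D}$ pairs $(a,b)$.
\item Each set $X_d(a,b)$ has at most $h(1+2^Dd)^{4D}$ elements.
\end{enumerate}
\end{cor}
\begin{proof}
If $x\in X_d(a,b)$, then $a$ and $b$ are ideals contained in $\Phi(x)$ and $\Phi(x^{-1})$ respectively. So (1) follows from Corollary~\ref{cor:Ideals}. For (2) we may assume $|a|,|b|\le d$. Put $M=2^Dd$. There are at most $(1+M)^{2D}$ pairs of enlargements $(E,F)$ of $a$ and $b$, and $|E|,|F|\le M$. Now apply Theorem~\ref{thm:Sandwich} and Proposition~\ref{prop:Glue}.
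\end{proof}

\section{The Haagerup inequality}\label{se:Haagerup}

\subsection{Summing over corners}\label{ss:Trilinear}
We write $f=\sum_wf(w)T_w$ for $f\in\Hq$, and we put $C_1=h^{3/2}2^{6D^2}\kappa^D$.

\begin{prop}\label{prop:Trilinear}
For $f_1,f_2,f_3\in\Hq^{\le d}$ we have
\[
|\tau(f_1f_2f_3)|\le C_1(1+d)^{10D}\|f_1\|_2\|f_2\|_2\|f_3\|_2.
\]
\end{prop}
\begin{proof}
For finite sets $a,b\subseteq\Phi^+$, put $F_i(a,b)=\sum_{x\in X_d(a,b)}|f_i(x)|$. We regard $F_i$ as a matrix with finitely many nonzero entries. Its Hilbert--Schmidt norm is bounded using the Cauchy--Schwarz inequality and both parts of Corollary~\ref{cor:Count}:
\[
\|F_i\|_{\mathrm{HS}}^2\le h(1+2^Dd)^{4D}\sum_{a,b}\ \sum_{x\in X_d(a,b)}|f_i(x)|^2\le h\,2^{4D^2}(1+d)^{6D}\|f_i\|_2^2.
\]
Let $(x,y,z)$ be a triangle with sides of length at most $d$, and let $a,b,c$ be the left corners of $x,y,z$. Then $x\in X_d(a,b)$, $y\in X_d(b,c)$ and $z\in X_d(c,a)$. Hence
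\[
\sum_{\text{triangles }(x,y,z)}|f_1(x)f_2(y)f_3(z)|\le\sum_{a,b,c}F_1(a,b)F_2(b,c)F_3(c,a)\le\prod_{i=1}^3\|F_i\|_{\mathrm{HS}}.
\]
We conclude with Corollary~\ref{cor:Coeff}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Main1}}
We pass to the operator norm by the standard device of repeated squaring. The vector $T_e$ is cyclic for the right multiplications, which are bounded and commute with $C^*_q(W)$. So $T_e$ is separating for $C^*_q(W)$, and the trace $\tau(f)=\langle fT_e,T_e\rangle$ is faithful on $C^*_q(W)$. By the spectral theorem, $\|f\|=\lim_{m}\|f^m\|_2^{1/m}$ whenever $f=f^*$.

Let $f\in\Hq^{\le d}$ be self-adjoint, and put $f_j=f^{2^j}$. The elements $f_j$ and $f_{j+1}$ lie in $\Hq^{\le2^{j+1}d}$, and $\|f_{j+1}\|_2^2=\tau(f_jf_jf_{j+1})$. So Proposition~\ref{prop:Trilinear} gives
\[
\|f_{j+1}\|_2\le C_1\,2^{10D(j+1)}(1+d)^{10D}\|f_j\|_2^2.
\]
Raise this inequality to the power $2^{-j-1}$ and iterate. Since $\sum_{j\ge0}2^{-j-1}=1$ and $\sum_{j\ge0}(j+1)2^{-j-1}=2$, we obtain
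\[
\|f\|=\lim_j\|f_j\|_2^{2^{-j}}\le2^{20D}C_1(1+d)^{10D}\|f\|_2.
\]
An arbitrary $f\in\Hq^{\le d}$ is of the form $f'+if''$, where $f',f''\in\Hq^{\le d}$ are self-adjoint and $\|f'\|_2,\|f''\|_2\le\|f\|_2$. The theorem follows, with $C=h^{3/2}2^{6D^2+20D+1}$.\qed

\subsection{Proof of Theorem~\ref{thm:Main3}}
The idea of combining averaging with a Haagerup inequality is taken from \cite{CKL21}.

Under the hypotheses of the theorem, $W$ has no nontrivial amenable normal subgroup \cite{Co09}. It contains a rank one isometry of its Davis complex \cite{CF10}, so it has a nondegenerate hyperbolically embedded subgroup \cite{Si18}. A group with these properties is not inner amenable \cite[Theorem~2.35]{DGO17}. In other words, the conjugation representation of $W$ on $\ell^2(W\setminus\{e\})$ has no almost invariant vectors.

The elements $U_s=(2T_s-p_s)/\sqrt{p_s^2+4}$ of $\Hq$ are self-adjoint unitaries. Put
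\[
\Theta_q(f)=\frac12f+\frac1{2|S|}\sum_{s\in S}U_sfU_s.
\]
This formula defines a contraction of $C^*_q(W)$. It also defines a positive contraction of $\ell^2(W)$ that fixes $T_e$. By Eq.~\eqref{eq:Hecke} and its right-handed analogue, the latter operator depends continuously on $q$ in norm. For $q=1$, its restriction to $\ell^2(W\setminus\{e\})$ has norm less than $1$, by the previous paragraph. So this restriction has norm $\theta<1$ for every $q$ close enough to $1$.

Fix such a $q$, and let $f\in\Hq^{\le d}$. Since $\Theta_q^m(f)\in\Hq^{\le d+2m}$, Theorem~\ref{thm:Main1} gives
\[
\|\Theta_q^m(f)-\tau(f)T_e\|\le C\kappa^D(1+d+2m)^{10D}\,\theta^m\|f\|_2,
\]
which tends to $0$. By density, $\Theta_q^m(f)\to\tau(f)T_e$ for all $f\in C^*_q(W)$. Every tracial state is invariant under $\Theta_q$, and so is equal to $\tau$. A nonzero closed two-sided ideal is stable under $\Theta_q$ and contains an element $f$ with $\tau(f)>0$. It therefore contains $T_e$.\qed

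\begin{question}
What is the smallest exponent that can replace $10D$ in Theorem~\ref{thm:Main1}? For exactly which $q$ is $C^*_q(W)$ simple?
\end{question}

\section{Groups acting on buildings}\label{se:Buildings}

Let $G$ be as in Theorem~\ref{thm:Main2}, and let $K$ be the stabilizer of a chamber. Normalize the Haar measure so that $K$ has measure $1$, and let $q_s+1$ be the number of chambers in a panel of type $s$.

The double cosets $KwK$ are indexed by $w\in W$. The measure of $KwK$ is $q_w=q_{s_1}\cdots q_{s_r}$, for any reduced word $w=s_1\cdots s_r$. Since $q_w=q_{w^{-1}}$, the group $G$ is unimodular. The map $T_w\mapsto q_w^{-1/2}\mathbf 1_{KwK}$ is an isomorphism from $\Hq$ onto the convolution algebra of $K$-bi-invariant functions in $C_c(G)$, and it preserves the $2$-norm; see \cite[Chapter~6]{AB08} and \cite{Pa06}. Putting $\ell(g)=\ell(w)$ for $g\in KwK$ defines a continuous proper length function on $G$.

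\subsection{Rapid decay}
The following proposition is Theorem~\ref{thm:Main2}(1).

\begin{prop}\label{prop:RD}
If $f_1,f_2\in C_c(G)$ and $f_1$ is supported on $\{g\mid\ell(g)\le d\}$, then
\[
\|f_1*f_2\|_2\le C\kappa^D(1+d)^{10D}\|f_1\|_2\|f_2\|_2.
\]
\end{prop}
\begin{proof}
We use the usual reduction to bi-invariant functions. For $f\in C_c(G)$, put
\[
f^\natural(g)=\Big(\int_{K\times K}|f(k^{-1}gk')|^2\,dk\,dk'\Big)^{1/2}.
\]
This function is $K$-bi-invariant and has the same $2$-norm as $f$. Moreover $f_1^\natural\in\Hq^{\le d}$.

Let $f_3\in C_c(G)$ and $\Lambda=\iint f_1(g)f_2(g')f_3(gg')\,dg\,dg'$. Replace $g$ by $k_1^{-1}gk_2$ and $g'$ by $k_2^{-1}g'k_3$, and average over $k_1,k_2,k_3\in K$. For fixed $g$ and $g'$, the average is the trace of a product of three integral operators on $L^2(K)$. Their Hilbert--Schmidt norms are $f_1^\natural(g)$, $f_2^\natural(g')$ and $f_3^\natural(gg')$. Hence
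\[
|\Lambda|\le\iint f_1^\natural(g)f_2^\natural(g')f_3^\natural(gg')\,dg\,dg'\le\|f_1^\natural*f_2^\natural\|_2\|f_3\|_2.
\]
Apply Theorem~\ref{thm:Main1} to $f_1^\natural$, and take the supremum over all $f_3$ with $\|f_3\|_2\le1$.
\end{proof}

\subsection{The Baum--Connes conjecture}
An \emph{unconditional completion} of $C_c(G)$ is its completion for an algebra norm such that $|f|\le|f'|$ implies that the norm of $f$ is at most that of $f'$. We use the following result.

\begin{thm}[Lafforgue \cite{La02}]\label{thm:Laf}
Let $G$ be a second countable locally compact group acting continuously, properly and isometrically on a uniformly locally finite, weakly geodesic, strongly bolic metric space. Let $\mathcal A$ be an unconditional completion of $C_c(G)$. Then the assembly map $\mu_{\mathcal A}\colon K_*^{\mathrm{top}}(G)\to K_*(\mathcal A)$ is an isomorphism. If the identity of $C_c(G)$ extends to a bounded homomorphism $i\colon\mathcal A\to C^*_r(G)$, then the Baum--Connes assembly map is $i_*\circ\mu_{\mathcal A}$.
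\end{thm}

Our group $G$ satisfies the hypothesis. Indeed, the Davis realization of the building is a proper CAT(0) space \cite[Chapter~18]{Da08}. The centers of the chambers form a discrete, coarsely dense $G$-orbit in it, which is thus uniformly locally finite and weakly geodesic. This orbit is strongly bolic, as is any coarsely dense subset of a CAT(0) space; see \cite{KS03,BK02}. The coarse midpoint axiom follows from the CN inequality. The four-point axiom follows from the quadrilateral inequality
\[
\delta(x,y')^2+\delta(x',y)^2\le\delta(x,y)^2+\delta(x',y')^2+2\delta(x,x')\delta(y,y'),
\]
where $\delta$ is the CAT(0) metric. When $\delta(x,x')$ and $\delta(y,y')$ are at most $r$, it shows that $\delta(x,y')+\delta(x',y)$ exceeds $\delta(x,y)+\delta(x',y')$ by at most $O(r^2/\delta(x,y))$.

\begin{proof}[Proof of Theorem~\ref{thm:Main2}(2)]
We follow the argument given for discrete groups in \cite{La00}. For $\sigma\ge0$, put $N_\sigma(f)=\|(1+\ell)^\sigma f\|_2$. Let $\sigma_0=10D+1$ and $\sigma=\sigma_0+1$, and write $\lambda(f)$ for the operator of left convolution by $f$ on $L^2(G)$.

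Decompose $f$ according to the value of $\ell$, and apply Proposition~\ref{prop:RD} and the Cauchy--Schwarz inequality. This gives a constant $C_0$ such that $\|\lambda(f)\|\le C_0N_{\sigma_0}(f)$. The same bound holds for right convolution, because $G$ is unimodular. Since
\[
(1+\ell(g_1\cdots g_m))^\sigma\le m^\sigma\sum_{i=1}^m(1+\ell(g_i))^\sigma,
\]
it follows that
\begin{equation}\label{eq:Sobolev}
N_\sigma(f_1*\dots*f_m)\le m^\sigma C_0^{m-1}\sum_{i=1}^mN_\sigma(f_i)\prod_{j\ne i}N_{\sigma_0}(f_j).
\end{equation}
The case $m=2$ shows that a multiple of $N_\sigma$ is an algebra norm. Its completion $\mathcal A$ is unconditional, and embeds in $C^*_r(G)$ as a dense subalgebra.

Let $f\in\mathcal A$ have spectral radius $\rho$ in $\mathcal A$. Taking all $f_i=f$ in Eq.~\eqref{eq:Sobolev} gives $\rho\le C_0N_{\sigma_0}(f)$. Apply this to the convolution power $f^m$, and use H\"older's inequality with $t=\sigma_0/\sigma$:
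\[
\rho^m\le C_0\,N_\sigma(f^m)^t\,\|f^m\|_2^{1-t}\le C_0\,N_\sigma(f^m)^t\big(\|\lambda(f)\|^{m-1}\|f\|_2\big)^{1-t}.
\]
Taking $m$-th roots and letting $m\to\infty$ gives $\rho\le\rho^t\|\lambda(f)\|^{1-t}$. So $\rho\le\|\lambda(f)\|$.

Now adjoin units, and suppose that $1+f$ is invertible in $C^*_r(G)^+$. By density, there is $f'\in\mathcal A$ such that $(1+f)(1+f')-1$ and $(1+f')(1+f)-1$ have operator norm less than $1$. They then have spectral radius less than $1$ in $\mathcal A$, so $1+f$ is invertible in $\mathcal A^+$. Thus $\mathcal A$ is a dense and spectrally invariant Banach subalgebra of $C^*_r(G)$. Such an inclusion induces an isomorphism in $K$-theory \cite[Appendix]{Bo90}, and we conclude by Theorem~\ref{thm:Laf}.
\end{proof}

\begin{remark}
Theorem~\ref{thm:Main2} concerns the group $G$ itself and trivial coefficients. Our proof does not give the Baum--Connes conjecture with arbitrary coefficients. Nor does it give rapid decay for uniform lattices in $G$, which in affine type would include Valette's conjecture for $p$-adic groups.
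\end{remark}

\begin{question}
Theorem~\ref{thm:Main1} holds for all positive parameters, whether or not they come from a building. Is $K_*(C^*_q(W))$ independent of $q$ for every Coxeter system of finite rank?
\end{question}

\end{document}
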